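\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsfonts,mathrsfs}
\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}
\def\fO{\mathfrak o}\def\p{\mathfrak p}\def\q{\mathfrak q}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fd{\mathfrak d}
\def\fg{\mathfrak g}\def\fm{\mathfrak m}\def\fn{\mathfrak n}
\def\cA{\mathscr A}\def\cC{\mathscr C}\def\cM{\mathscr M}
\def\cP{\mathscr P}\def\cV{\mathscr V}
\def\N{\mathrm N}\def\one{\mathbf 1}
\def\ord{\operatorname{ord}}\def\disc{\operatorname{disc}}
\def\Res{\operatorname{Res}}\def\pr{\operatorname{pr}}
\begin{document}
\title[Boundary maps for $K_2$ of curves]
{Boundary maps for $K_2$ of curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
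\maketitle

This paper is concerned with the part of $K_2$ of a curve over a number field which is due to bad reduction. We prove that, for every curve, this part has the rank predicted by Beilinson, Bloch and Grayson.

The proof is by duality. If the rank were too small, the Gersten complex of a regular model would carry a reciprocity law of an unexpected kind. We test this law on a large finite family of divisors which meet each other only in points of small norm. The resulting linear system is so overdetermined that all its solutions can be listed, and the supposed law is not among them.

\subsection{The boundary map}\label{s01}
Let $k$ be a number field with ring of integers $\fO$, let $C$ be a smooth projective geometrically connected curve over $k$, and let $X$ be a regular projective flat model of $C$ over $\fO$. There is an exact localization sequence
\begin{equation}\label{eq:loc}
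K_2(X)_\Q\to K_2(C)_\Q\overset{\partial}{\longrightarrow}
\bigoplus_v K_1'(X_v)_\Q\to K_1(X)_\Q\to K_1(C)_\Q ,
\end{equation}
where $v$ runs through the finite places of $k$. The group $K'_1(X_v)_\Q$ is zero if the fiber $X_v$ is smooth. If $X_v$ is split semistable, it is the first homology of the dual graph.

The conjectures of Beilinson \cite{Be} and Bloch--Grayson \cite{BG} describe the dimension of $K_2(C)_\Q$ as a sum of two terms. The image of $K_2(X)_\Q$ should be accounted for by the infinite places, and $\partial$ should be surjective. Our main result is the second assertion.

\begin{thm}\label{thm:main}
For all $k$, $C$ and $X$ as above, the map $\partial$ in \eqref{eq:loc} is surjective. Equivalently, $K_1(X)_\Q\to K_1(C)_\Q$ is injective.
\end{thm}

For an elliptic curve, $K_1'(X_v)_\Q$ has dimension one if the reduction is split multiplicative, and is zero otherwise \cite{BG}. Hence we obtain:

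\begin{cor}
Let $C$ be an elliptic curve over a number field. Then the dimension of the cokernel of $K_2(X)_\Q\to K_2(C)_\Q$ is the number of places of split multiplicative reduction. In particular $K_2(C)$ has an element of infinite order as soon as there is one such place.
\end{cor}

We prove nothing about the size of $K_2(X)_\Q$ itself.

\subsection{Earlier work}
Non-integral elements were discovered numerically by Bloch and Grayson \cite{BG}, and Schappacher and Scholl \cite{SS} computed the boundary of the Eisenstein symbol. These constructions, like those in higher genus (\cite{DJZ}, \cite{LJ}, \cite{NY}), rest on torsion divisor classes or on equations of a special shape, and they do not apply to a general curve. For elliptic curves over global fields of positive characteristic, the analogue of Theorem \ref{thm:main} is due to Kondo and Yasuda \cite{KY}, who use Drinfeld modular curves; see also P\'al \cite{Pa}.

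Several ideas below are borrowed from other contexts. Collecting more relations than there are small primes is the principle of index calculus, cf.\ \cite{HM}. Deducing a vanishing theorem with real coefficients from a spectral estimate goes back to Garland \cite{Ga}, and our estimates are of Tur\'an--Kubilius type. The treatment of very small primes is the $W$-trick of Green and Tao \cite{GT}. Large sieve inequalities in which the number field varies were developed by Thorner and Zaman \cite{TZ}; in \S\ref{s32} we prove a simple one for Hecke characters by the duality method of Hal\'asz and Montgomery.

\subsection{Notations and conventions}
We write $\gamma$ for the genus of $C$, and $\N$ for the absolute norm of an ideal, a closed point or a zero-cycle. The tame symbol is $\partial_P\{f,g\}=\pm(g^{\ord_Pf}/f^{\ord_Pg})(P)$. The \emph{zeros} of $f\in H^0(C,\mathscr O(D))$ are its zeros as a section. Hecke characters are unitary. The \emph{frequency} of a Hecke character is the largest absolute value of the parameters of its archimedean components. The symbol $\E$ denotes an average.

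\subsection{Results used}\label{s04}
Besides the Weil bound for curves we use the following facts.
\begin{enumerate}
\item[(a)] (\cite{Mi}, see also \cite{Ka}.) Fix $A>0$. Let $\psi$ be a Hecke character of $k$ whose frequency and the norm of whose conductor are at most $(\log Y)^A$. Then $\sum_{\N\p\le Y}\psi(\p)=O(Y(\log Y)^{-A})$, unless $\psi=\N^{it}$. In that case the prime ideal theorem holds with this error.
\item[(b)] (\cite{IK} Chapter 5.) For number fields of bounded degree, the residue of the zeta function is at most a fixed power of the logarithm of the discriminant. If $\chi$ is not of the form $\N^{it}$, then $L(s,\chi)$ is entire, and in $\mathrm{Re}\,s\ge3/4$ it is bounded polynomially in the discriminant, the conductor, the frequency and $|s|$.
\item[(c)] (\cite{Se} Chapters 12, 13.) In a box of side $B$ in a fixed lattice, a thin set has density $O(B^{-1/2}\log B)$. The same bound holds, uniformly, for sets which omit a fixed positive proportion of the residue classes modulo every large prime.
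\item[(d)] (Ostrowski; a special case of \cite{Ax}.) The logarithms of algebraic functions which are multiplicatively independent modulo constants are algebraically independent.
\end{enumerate}

\section{Reciprocity laws on arithmetic surfaces}\label{s1}

In this section we put Theorem \ref{thm:main} into a dual form and prepare the local data at a bad place. The proof of the theorem will be completed in \S\ref{s45}.

\subsection{First reductions}
Let $k'/k$ be finite, and let $\pi:X'\to X$ be a morphism from a regular model of $C_{k'}$. Then $\pi_*\pi^*$ is multiplication by a class of non-zero rank, which is invertible in $K_0(X)_\Q$. So $\pi^*$ is injective on $K_1(X)_\Q$, and the theorem for $X'$ implies the theorem for $X$. Blowing up a closed point changes $K_1$ by a finite group, so the theorem does not depend on the regular model.

By semistable reduction, followed by further extensions, we may therefore assume the following. The field $k$ is totally imaginary and $X$ is semistable. In each singular fiber the components are smooth and geometrically irreducible, two of them meet in at most one point, this point is rational, and each component has at least three rational points which are not nodes.

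Let $\varGamma_v$ be the dual graph of $X_v$, with the edges oriented in some way. Write $E_i$ for the component belonging to a vertex $i$, and $E(e)$ for the component at the origin of an edge $e$. We have
\[ K_1'(X_v)_\Q=\operatorname{Ker}\Big(\bigoplus_i\kappa(E_i)^\times\to\bigoplus_{x}\Z\Big)_\Q\cong H_1(\varGamma_v,\Q). \]
The isomorphism takes orders at the nodes. It is bijective because the groups $\operatorname{Pic}^0(E_i)$ and the groups of constants are finite.

\subsection{The dual statement}
From now on we suppose that $\partial$ is not surjective. Then there are real $1$-cochains $\omega_v$ on the graphs $\varGamma_v$, not all of them coboundaries, such that
\[ R=\sum_vR_v,\qquad R_v(\xi)=\sum_e\omega_v(e)\,\ord_e\big(\partial_{E(e)}\xi\big), \]
vanishes on the image of $K_2(C)$ in $K_2(k(C))$. This image is the kernel of the tame symbols at the closed points of $C$. Hence there are homomorphisms $\varphi_P:\kappa(P)^\times\to\R$ with
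\begin{equation}\label{eq:rec}
\sum_{P\in C}\varphi_P(\partial_P\{f,g\})=R\{f,g\}\qquad\text{for all }f,g\in k(C)^\times .
\end{equation}
We have no information on the size of the $\varphi_P$.

The functional $R_v$ is also defined for functions on $C_{k_v}$. Let $F(i)$ and $G(i)$ be the orders of $f$ and $g$ along $E_i$. If $F=G=0$, then $R_v\{f,g\}=0$. If the horizontal parts of the divisors of $f$ and $g$ avoid the nodes, then
\begin{equation}\label{eq:trop}
R_v\{f,g\}=\sum_{e=(i,j)}\omega_v(e)\big(F(i)G(j)-F(j)G(i)\big).
\end{equation}

Fix a place $v_0$ at which $\omega=\omega_{v_0}$ is not a coboundary. Blow up a smooth rational point of $X_{v_0}$. This attaches a leaf $o$ to $\varGamma=\varGamma_{v_0}$, and we extend $\omega$ by zero. Let $\Delta F(i)=\sum_{j\sim i}(F(i)-F(j))$ be the Laplacian of $\varGamma$. Define the Green function $\fg$ by $\Delta\fg(i,\cdot)=\one_i-\one_o$ and $\fg(i,o)=0$. It is symmetric, and $\fg(i,i)>0$ for $i\ne o$.

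\subsection{Sections at the bad place}
\begin{lem}\label{lem:types}
There are disjoint effective divisors $D$, $D'$ on $C$, of degrees $\delta\ge2\gamma+5$ and $\delta'\ge4\delta+10$, positive integers $n$, $n'$, and for each vertex $i$ sections $f_i$ of $\mathscr O(D)$ and $g_i$ of $\mathscr O(D')$ over $k_{v_0}$, with the following properties.
\begin{enumerate}
\item The zeros of $f_i$ and $g_i$ reduce to smooth points of $X_{v_0}$ on $E_i\cup E_o$. No zero of an $f_i$ has the same reduction as a zero of a $g_j$.
\item The orders of $f_i/f_o$ and $g_i/g_o$ along $E_j$ are $n\,\fg(i,j)$ and $n'\fg(i,j)$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose points $P_i\in C(k_{v_0})$ reducing to smooth points of the fiber on $E_i$, with $P_o$ not a Weierstrass point. The Abel--Jacobi map from the $\gamma$-th symmetric power of $C$ to the Jacobian $J$ is \'etale at $\gamma P_o$. So every class near zero in $J(k_{v_0})$ has the form $H-\gamma P_o$, with $H$ effective and supported in the residue disc of $P_o$.

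Let $D_0$ be an effective divisor on $C$ of degree $d\ge2$. Since $J(k_{v_0})$ is profinite, for every sufficiently divisible $n$ we have
\[ nD_0\sim nP_i+(nd-n-\gamma)P_o+H_i \]
with such divisors $H_i$. Put $D=nD_0$, and let $f_i$ have the right hand side as its divisor of zeros. Scale $f_i$ so that $f_i/f_o$ has order zero along $E_o$. The divisor of $f_i/f_o$ has degree zero on every $E_j$. Hence its vertical part $F$ satisfies $\Delta F=n(\one_i-\one_o)$, which is (2).

Construct $D'$ and the $g_i$ in the same way, from a divisor disjoint from $D_0$, points with other reductions, and a much larger $n'$.
\end{proof}

Put $r(i,j)=R_{v_0}\{f_i/f_o,\,g_j/g_o\}$.

\begin{lem}\label{lem:graph}
Suppose that $\lambda\in\R$ and that
\[ \lambda\,r(i,j)=\alpha(i)+\beta(j)+\big(a(i)+b(j)\big)\fg(i,j) \]
for all vertices $i,j$, with some functions $\alpha,\beta,a,b$. Then $\lambda=0$.
\end{lem}
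\begin{proof}
Taking $i=o$ or $j=o$ shows that $\alpha(i)+\beta(j)=0$. By \eqref{eq:trop} we have $r(i,i)=0$, so $b(i)=-a(i)$ for $i\ne o$. The functions $\fg(i,\cdot)$ span the functions vanishing at $o$. By bilinearity we get, for all such functions $F$ and $G$,
\begin{multline*}
\lambda nn'\sum_{e=(i,j)}\omega(e)\big(F(i)G(j)-F(j)G(i)\big)
=\sum_ia(i)\,(G\Delta F-F\Delta G)(i)\\
=\sum_{e=(i,j)}\big(a(i)-a(j)\big)\big(F(i)G(j)-F(j)G(i)\big).
\end{multline*}
Take for $F$ and $G$ the indicator functions of the two ends of an edge not containing $o$. There are no multiple edges, so $\lambda nn'\omega(e)=a(i)-a(j)$. As $o$ is a leaf, $\lambda\omega$ is a coboundary.
\end{proof}

\section{The infinite places}\label{s2}

We next extend Lemma \ref{lem:graph} by archimedean terms. The result is the finite-dimensional problem to which everything will be reduced.

\subsection{Clusters}
A \emph{row cluster} $\kappa$ consists of a vertex $i(\kappa)$ and a \emph{center} $f_\kappa\in H^0(C,\mathscr O(D))\otimes_\Q\R$. A \emph{column cluster} $\theta$ consists of a vertex $i(\theta)$ and a center $g_\theta\in H^0(C,\mathscr O(D'))\otimes_\Q\R$. A center has one component for each infinite place, and its zeros are the zeros of all its components. We take the same large number $h$ of row clusters and of column clusters for each vertex. We require that
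\begin{equation}\label{eq:norm}
f_\kappa(D')=g_\theta(D)=1\quad\text{at each infinite place,}
\end{equation}
and that all zeros of all centers be simple, distinct and outside $D+D'$. We abbreviate $\fg(i(\kappa),i(\theta))$ to $\fg(\kappa,\theta)$, and similarly for $r$.

The \emph{row functions} of $\kappa$ are the following functions of $\theta$:
\[ 1,\qquad \fg(\kappa,\theta)\ \ (\text{omitted if }i(\kappa)=o),\qquad \log|g_\theta(z)|\ \ (z\text{ a zero of }f_\kappa). \]
The \emph{column functions} of $\theta$ are the following functions of $\kappa$:
\[ 1,\qquad \fg(\kappa,\theta)\ \ (\text{omitted if }i(\theta)=o),\qquad \log|f_\kappa(y)|\ \ (y\text{ a zero of }g_\theta). \]
Let $\cA_\theta$ be the span of the column functions of $\theta$.

\begin{prop}\label{prop:model}
For large $h$ the centers can be chosen so that the following holds.
\begin{enumerate}
\item The row functions of each $\kappa$ are linearly independent, and so are the column functions of each $\theta$.
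\item Suppose that $\lambda r(\kappa,\theta)+\ell_\kappa(\theta)+\ell'_\theta(\kappa)=0$ for all $\kappa,\theta$, where $\ell_\kappa$ and $\ell'_\theta$ are combinations of row and column functions, respectively. Then $\lambda=0$. Moreover there are numbers $a_v$ such that all terms $\log|g_\theta(z)|$ at the infinite place $v$ have coefficient $a_v$, and all terms $\log|f_\kappa(y)|$ at $v$ have coefficient $-a_v$.
\end{enumerate}
\end{prop}

\subsection{Proof of Proposition \ref{prop:model}}
By Weil reciprocity and \eqref{eq:norm} we have, for all $\kappa$, $\theta$ and at each infinite place,
\begin{equation}\label{eq:weil}
\sum_z\log|g_\theta(z)|=\sum_y\log|f_\kappa(y)|.
\end{equation}
Regard the $g_\theta(z)$ and $f_\kappa(y)$ as algebraic functions of the centers. Along the divisor where a given $z$ meets a given $y$, just two of them vanish, namely $g_\theta(z)$ and $f_\kappa(y)$, and they vanish to the same order. So Weil reciprocity accounts for all multiplicative relations modulo constants. Apply \S\ref{s04}\,(d), treating the centers and their complex conjugates as independent variables. It follows that the logarithms fill a Zariski dense subset of the linear space defined by \eqref{eq:weil}. It therefore suffices to prove (1) and (2) at a general point of this linear space. There (1) is clear.

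The equations in (2) have the form $Mu=0$, where $u$ is the vector of coefficients and the rows of the matrix $M$ are indexed by the pairs $(\kappa,\theta)$. The rank of $M$ is constant near a general point. Hence $w\dot Mu=0$ whenever $wM=0$ and $Mu=0$, for every derivative $\dot M$ of $M$. Take the derivative which increases one $\log|g_\theta(z)|$ and one $\log|f_\kappa(y)|$, for the same $\kappa$, $\theta$ and the same place. If $w(\kappa,\theta)\ne0$, we find that the coefficients of these two terms have sum zero.

For a fixed pair of vertices there are $h^2$ equations involving $O(h)$ unknowns. So some $w\ne0$ with $wM=0$ is supported on these equations. By the symmetry among clusters with the same vertex, at a general point each pair $(\kappa,\theta)$ lies in the support of some such $w$. This gives the numbers $a_v$. The archimedean terms now cancel by \eqref{eq:weil}. Keeping one row cluster and one column cluster for each vertex, we get $\lambda=0$ from Lemma \ref{lem:graph}.\qed

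\section{Divisors which meet in points of small norm}\label{s3}

The clusters are now fixed. We replace each of them by a large set of global sections, and count the pairs of sections whose divisors meet only in points of small norm. The main result of this section is Proposition \ref{prop:moments}.

\subsection{Rows and columns}\label{s31}
Let $\varLambda$ and $\varLambda'$ be the lattices of sections over $X$ of the closures of $D$ and $D'$. Let $\varSigma$ be a finite set of finite places containing the divisors of $2\delta$, the places of the singular fibers, and those where the two closures meet. We scale the $f_i$ by a common factor, and likewise the $g_i$, so that they are integral. For $v\in\varSigma$ other than $v_0$ we fix integral sections $f_v$, $g_v$ over $k_v$ without common zeros.

Let $Y\to\infty$, and put $L=\log Y$ and $w=\log L$. We use large constants
\[ C_0,\quad b,\quad m,\quad A,\quad A_1,\quad A_2,\quad A_3, \]
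each chosen sufficiently large in terms of the preceding ones and the data above. Exponents written $O(1)$ never depend on $A,A_1,A_2,A_3$. Put $B=Y^b$, and define $T$ by $(B^{\delta'}T^\delta)^{[k:\Q]}=Y^m$. Let $\fm$ be the product of a fixed high power of the primes in $\varSigma$ and of all primes $\p\notin\varSigma$ with $\N\p\le w$. Then $\N\fm=L^{O(1)}$.

A \emph{row} in $\kappa$ is an $f\in\varLambda$ such that $f/B$ lies in a box of side $1/L$ around $f_\kappa$, and whose class modulo $\fm$ is that of $f_{i(\kappa)}$ at $v_0$, of $f_v$ at the other $v\in\varSigma$, and of the function $1$ at the remaining primes of $\fm$. A \emph{column} in $\theta$ is a $g\in\varLambda'$ satisfying the analogous conditions with $T$ in place of $B$. Let $Z_f$, $Z_g$ be the zero schemes in the part of $X$ outside $\varSigma$. Let $A_f$, $A_g$ be the \'etale $k$-algebras of their generic fibers.

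The \emph{row functions of $f$} are the functions $1$, $\fg(\kappa,\theta)$ and $\log|g(z)/T|$ of a column $g$, where $z$ runs through the complex zeros of $f$. The \emph{column functions of $g$} are the functions $1$, $\fg(\kappa,\theta)$ and $\log|f(y)/B|$ of a row $f$. We make the same omissions as before. These functions differ by $O(1/L)$ from those of the clusters.

By Lemma \ref{lem:types}, the valuation of $g$ at a prime of $A_f$ above $v_0$ is the sum of a number independent of $g$ and a fixed multiple of $\fg(\kappa,\theta)$. Above the other places of $\varSigma$ it is independent of $g$. Hence:
\begin{equation}\label{eq:low}
\begin{minipage}{0.82\textwidth}
For each place of $A_f$ above $\varSigma$ or $\infty$, the logarithm of the absolute value of $g$ is a combination of the row functions of $f$. The same holds with rows and columns interchanged.
\end{minipage}
\end{equation}
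Apply the product formula in $A_f$ and in $A_g$. It shows that
\begin{equation}\label{eq:prod}
\log\big(\N(Z_f\cdot Z_g)/Y^m\big)
\end{equation}
is a combination of the row functions of $f$, and also a combination of the column functions of $g$, with bounded coefficients in both cases. It equals $\log t_{\kappa\theta}+O(1/L)$, for constants $t_{\kappa\theta}$ independent of $b$ and $m$. The function $\kappa\mapsto\log t_{\kappa\theta}$ lies in $\cA_\theta$.

We denote by $\disc(f)$ and $\Res(f,f')$ the polynomials which vanish when $f$ has a multiple zero and when $f,f'$ have a common zero, respectively. Enlarging $\varSigma$ at the outset, we assume that they keep this meaning modulo all $\p\notin\varSigma$. Let $\cP$ be the set of primes $\p$ of $k$ with $Y/2<\N\p\le2Y$, and put $Q=|\cP|$. Let $\varPi$ be the set of rational points of the fibers $X_\p$, $\p\in\cP$. The \emph{size} of $x\in\varPi$ is $s_x=\N x/Y$. Let $\varPi_f$ be the set of $x\in\varPi\cap Z_f$ not lying above a divisor of $\disc(f)$. These points are primes of $A_f$ of degree one over $k$.

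\subsection{Hecke characters of the rows}\label{s32}
Consider rows $f$ for which $A_f$ is a field whose normal closure over $k$ has group $S_\delta$. Call a Hecke character of $A_f$ or of $k$ \emph{moderate} if its frequency is at most $Y$ and its conductor divides an ideal of $\fO$ of norm at most $B^{C_0}$. For characters $\chi$ of $A_f$ and $\psi$ of $k$ put
\[ S(\chi)=Q^{-1}\sum_{x\in\varPi_f}\chi(x),\qquad S(\psi)=Q^{-1}\sum_{\p\in\cP}\psi(\p). \]
Characters $\chi$, $\chi'$ of fields $K$, $K'$ are said to \emph{resonate} if, on some factor $K''$ of $K\otimes_kK'$, the character $(\chi\circ N_{K''/K})(\overline{\chi}{}'\circ N_{K''/K'})$ has the form $\N^{it}$.

\begin{lem}\label{lem:sieve}
There is an integer $j$, independent of $m$, with the following property. Put $\eta=1/(100j)$, and let $\tau\ge Y^{-\eta}$. A family of moderate characters $\chi_\nu$ of such fields, of which no two resonate and for which $|S(\chi_\nu)|\ge\tau$, has at most $L^{O(1)}\tau^{-2j}$ members.
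\end{lem}
\begin{proof}
Let $a_\nu(\p)$ be the sum of $\chi_\nu$ over the primes of degree one above $\p$, or zero if $\p$ lies below the discriminant or the conductor. Extend $a_\nu$ multiplicatively to squarefree ideals $\fn$ of $\fO$. For $\nu\ne\nu'$, the Dirichlet series of $a_\nu\overline{a}_{\nu'}$ is the product of the $L$-functions of the characters in the definition of resonance and of an Euler product which is $B^{O(1)}$ in $\mathrm{Re}\,s\ge3/4$.

Put $Z=(2Y)^j$, and let $V$ be a fixed smooth majorant of $[4^{-j},1]$ with compact support in $(0,\infty)$. By \S\ref{s04}\,(b),
\[ \sum_\fn V(\N\fn/Z)\,a_\nu(\fn)\overline{a}_{\nu'}(\fn)\ll Z^{3/4}B^{C_1}, \]
where $C_1$ is independent of $j$. Choose $j$ so that this is $O(Z/Y)$. For $\nu=\nu'$ the sum is at most $ZL^{O(1)}$, because $|a_\nu(\p)|\le\delta$.

The sum of $a_\nu$ over the products of $j$ distinct primes of $\cP$ equals $(Q^j/j!)(S(\chi_\nu)^j+O(1/Q))$. Suppose that there are $I$ characters. Multiply these sums by suitable numbers of modulus one, add, and apply Cauchy's inequality. This gives
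\[ (IQ^j\tau^j)^2\ll Q^j\big(IZL^{O(1)}+I^2Z/Y\big). \]
Since $Z\le Q^jL^{O(1)}$ and $\tau^{2j}\ge Y^{-1/50}$, the lemma follows.
\end{proof}

\begin{prop}\label{prop:hecke}
All but a proportion $O(Y^{-5})$ of the rows $f$ have the following properties.
\begin{enumerate}
\item $A_f$ is a field whose normal closure has group $S_\delta$.
\item For every moderate character $\chi$ of $A_f$, either $|S(\chi)|\le Y^{-\eta}$, or $\chi=\psi\circ N_{A_f/k}$ and $|S(\chi)-S(\psi)|\le Y^{-\eta}$. The second alternative holds for $\chi=\N^{it}$.
\end{enumerate}
\end{prop}
\begin{proof}
The monodromy group of the hyperplane sections of a curve in characteristic zero is $S_\delta$. By \S\ref{s04}\,(c), property (1) fails for a proportion $O(B^{-1/3})$ of the rows. Since $\disc$ is not a constant multiple of a square, the same bound holds for the rows whose discriminant lies in a given class of $k^\times/k^{\times2}$, uniformly in the class.

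Take a maximal non-resonating family of moderate characters $\chi_\nu$ of fields $A_{f_\nu}$ satisfying (1), with $|S(\chi_\nu)|>Y^{-\eta}$. It has at most $Y^{1/10}$ members. Discard the rows whose discriminant is in the square class of some $\disc(f_\nu)$. Let $f$ be one of the remaining rows, and suppose $|S(\chi)|>Y^{-\eta}$. Then $\chi$ resonates with some $\chi_\nu$. The normal closures of $A_f$ and $A_{f_\nu}$ are linearly disjoint, because $\delta\ge5$ and their quadratic subfields differ.

\medskip\noindent
{\it Claim. Up to characters $\N^{it}$, both $\chi$ and $\chi_\nu$ come from one character $\psi$ of $k$.}

\medskip\noindent
{\it Proof of Claim.} Let $H$, $H'$ be the Weil groups of $A_f$, $A_{f_\nu}$ inside the Weil group $W_k$, and let $N$, $N'$ be those of the normal closures. Then $W_k=NN'$. After twisting, $\chi$ and $\chi_\nu$ agree on $H\cap H'$. Their common restriction to $N\cap N'$ is invariant under $H$ and $H'$, hence under $W_k$. So $(u,u')\mapsto\chi([u,u'])$ on $N\times N'$ induces a bimultiplicative pairing on $S_\delta\times S_\delta$. It is trivial if $u'\in H$, that is, on a subgroup $S_{\delta-1}$ of the second factor. Therefore it is trivial. Thus $\psi(uu')=\chi(u)\chi_\nu(u')$ is a character of $W_k$. It extends $\chi$ since $H=N(H\cap N')$, and it extends $\chi_\nu$ for the same reason.\qed

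\medskip
As $A_{f_\nu}/k$ has no non-trivial abelian subextension, $\chi_\nu$ determines $\psi$ up to $\N^{it}$. So it remains to check the second alternative for $\psi=\psi_\nu\N^{it}$, where $|t|\le2Y$ and $\psi_\nu$ runs through a fixed list of $O(Y^{1/10})$ characters. We include the trivial character in the list.

Let $n_\p$ be the number of points of $\varPi_f$ above $\p$. It is at most $\delta$ and depends only on $f$ modulo $\p$. Its mean is $1+O(Y^{-1/2})$ by the Weil bound. Since $b$ is large, any forty of the $n_\p$ are independent up to a negligible error. The fortieth moment shows that, for fixed $\psi$, we have $|\sum_\p\psi(\p)(n_\p-1)|\le Y^{3/4}$ outside a proportion $O(Y^{-10})$ of the rows. It suffices to apply this to the $\psi_\nu$ and to a set of values of $t$ with spacing $Y^{-1/4}$.
\end{proof}

\subsection{Exceptional moduli}\label{s33}
Call an ideal $\q$ \emph{exceptional} if it is the conductor of a moderate character $\psi$ of $k$, not of the form $\N^{it}$, with frequency at most $L^{A_2+2}$ and $|S(\psi)|>L^{-A_3}$. By Lemma \ref{lem:sieve}, the number of exceptional ideals is bounded by a power of $L$. By \S\ref{s04}\,(a), their norms exceed every fixed power of $L$ for large $Y$. We remove their prime divisors from $\cP$. This changes the sums $S(\cdot)$ by $O(Y^{-1/2})$, which is harmless.

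A non-zero ideal $\fb$ of norm at most $B^{C_0}$ is \emph{admissible} if
\[ \N(\fb+\q)\le(\N\q)^{1/10}\ \text{ for all exceptional }\q,\qquad
\sum_{\p\mid\fb,\ \p\nmid\fm}\frac1{\N\p}\le(\log w)^{-1/2}. \]

\begin{lem}\label{lem:adm}
Let $\varPhi$ be one of the polynomials $\disc(\cdot)$ and $\Res(f_0,\cdot)$, where $f_0$ is a row which is non-zero modulo every $\p\notin\varSigma$. Among the rows $f$ of a cluster passing through at most two given points of $\varPi$, the proportion for which $\varPhi(f)$ is not admissible is $O(L^{-A})$.
\end{lem}
\begin{proof}
The polynomial $\varPhi$ has bounded degree and bounded content, and it is non-zero modulo every $\p\notin\varSigma$. Let $\q'$ be prime to $\cP$, of norm at most $B^{C_0}$. The proportion of rows with $\q'\mid\varPhi(f)$ is at most $L^{O(1)}(\N\q')^{-c}$ for some $c>0$. For $\N\q'\le B^{1/2}$ this is the usual bound for the number of solutions of a congruence. For a prime of norm above $B^{1/4}$ it follows by counting in one variable at a time. In the remaining case $\q'$ has a divisor of norm between $B^{1/4}$ and $B^{1/2}$. Summing over the divisors $\q'$ of exceptional ideals $\q$ with $\N\q'>(\N\q)^{1/10}$ disposes of the first condition.

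In the second condition the primes of norm above $L^2$ contribute $O(1/L)$. So if it fails, then $\varPhi(f)$ has at least $u=\lceil w/(2\sqrt{\log w})\rceil$ prime divisors with norm in $(w,L^2]$. The proportion of such rows is at most
\[ \frac1{u!}\Big(\sum_{w<\N\p\le L^2}\frac{O(1)}{\N\p}\Big)^{u}\le\exp\big(-w\sqrt{\log w}/3\big), \]
which is smaller than any fixed power of $1/L$.
\end{proof}

From now on we retain only the rows which satisfy Proposition \ref{prop:hecke}, are non-zero modulo all $\p\notin\varSigma$, and have admissible discriminant. Let $\mu$ be the measure on these rows which is uniform of mass one on each cluster. Among the rows through one or two given points we have lost a proportion $o(1)$. Hence, uniformly in $S\subset\varPi$ with $|S|\le2$,
\begin{equation}\label{eq:inc}
\mu\{f\in\kappa: S\subset\varPi_f\}=(1+o(1))\prod_{x\in S}\N x^{-1}.
\end{equation}
A proportion $O(1/Y)$ of these rows passes through a given third point. By Proposition \ref{prop:hecke}\,(2) we have $|\varPi_f|=(1+o(1))Q$, and the sizes of the points of $\varPi_f$ become equidistributed in $\varOmega=[1/2,2]$, uniformly in $f$.

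A pair of rows $(f,f')$ is \emph{regular} if $\Res(f,f')$ is admissible and the complex zeros of $f$ have distance at least $L^{-A_1}$ from those of $f'$. By Lemma \ref{lem:adm} and the choice of $A_1$:
\begin{equation}\label{eq:reg}
\begin{minipage}{0.82\textwidth}
For fixed $f$, among the rows $f'$ through at most two given points of $\varPi$, the proportion with $(f,f')$ not regular is $O(L^{-A})$.
\end{minipage}
\end{equation}

\subsection{Moments}\label{s34}
Fix a column cluster $\theta$, and let $\E_g$ be the average over its columns. Put $W(f,g)=c_f$ if the cycle $Z_f\cdot Z_g$ is a sum of $m$ distinct points of $\varPi_f$, and $W(f,g)=0$ otherwise. The constant $c_f$ is determined by $\E_gW(f,g)=1$; we shall see that this is possible. For $S\subset\varPi_f$ let $W(f,S)$ be the function $W(f,g)\one[S\subset Z_g]$ of $g$.

Let $s_1,\dots,s_m$ be independent and uniform in $\varOmega$, and condition them on $s_1\cdots s_m=t_{\kappa\theta}$. Since $m$ is large, the law of one or two of them has a continuous positive density with respect to the uniform law. We denote these densities by $\rho$, and write $\rho(S)$ for their value at the sizes of the points of $S$, with $\rho(\emptyset)=1$. For $f\in\kappa$ put
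\[ \pi(f,S)=\frac{m!}{(m-|S|)!}\;\rho(S)\;Q^{-|S|}. \]

Consider rows $f_1,\dots,f_n$ with $n\le3$, and subsets $S_i\subset\varPi_{f_i}$ with $|S_i|\le2$. Let $n(x)$ be the number of $i$ with $x\in S_i$. We call these data \emph{regular} if the pairs $(f_i,f_{i'})$, $i\ne i'$, are regular, and if every point of $\bigcup S_i$ lying on $Z_{f_{i'}}$ belongs to $S_{i'}$.

\begin{prop}\label{prop:moments}
We have $c_f\le L^{O(1)}$. For arbitrary data,
\begin{equation}\label{eq:crude}
\E_g\prod_iW(f_i,S_i)\le L^{O(1)}\prod_{x\in\bigcup S_i}\N x^{-1}.
\end{equation}
For regular data we have, uniformly,
\begin{equation}\label{eq:moments}
\E_g\prod_iW(f_i,S_i)=(1+o(1))\prod_i\pi(f_i,S_i)\prod_{x\in\bigcup S_i}\N x^{\,n(x)-1}.
\end{equation}
\end{prop}

Note that the right hand sides of \eqref{eq:crude} and \eqref{eq:moments} differ by a factor at most $L^{O(1)}$.

\begin{proof}
A column passes through up to eight given points of $\varPi$ with the expected probability. So \eqref{eq:crude} follows from the bound for $c_f$. Let the data be regular. Let $\fd$ be the product of $\fm$, the $\disc(f_i)$, the $\Res(f_i,f_{i'})$ for $i<i'$, the primes below the points of the $S_i$, and a fixed ideal to be specified. We have $\N(\delta\fd)\le B^{C_0}$. By admissibility, no exceptional ideal divides $\delta\fd$.

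\medskip\noindent
{\it Step 1. One row.} Let $f=f_i$, $S=S_i$ and $m'=m-|S|$. The restriction $u\in A_f$ of a column through $S$ lies in a fractional ideal $\fa$, depending only on $f$, $S$ and $\theta$, such that $u\fa^{-1}$ is prime to $\varSigma$ and describes the cycle $Z_f\cdot Z_g-\sum_{x\in S}x$. We count the $u$ and the tuples $x_1,\dots,x_{m'}\in\varPi_f$, prime to $\fd$, with
\[ u\fa^{-1}=x_1\cdots x_{m'}. \]
Here $u$ is restricted to a given generating class of $\fa/\fd\fa$, and to a given box of relative side $L^{-A_2}$ in $A_f\otimes\R$ which meets the values of the columns.

Approximate the box from inside and outside by smooth functions varying on the scale $L^{-A_2-1}$. Apply Fourier inversion on the id\`ele class group of $A_f$ modulo the finite unit id\`eles congruent to $1$ modulo $\fd$. The count becomes an integral of $S(\chi)^{m'}$ against the Fourier transform of the smooth function. The characters $\chi$ have conductor dividing $\fd$, and omitting the $O(1)$ points above $\fd$ changes $S(\chi)$ by $O(1/Q)$. The characters fall into classes $\{\chi\N^{it}\}$. Relative to the main term, a class contributes at most $L^{O(A_2)}\sup_t|S(\chi\N^{it})|^{m'}$.

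Frequencies above $Y$ are negligible by the rapid decay of the Fourier transform. There remain at most $B^{C_2}$ classes, with $C_2$ independent of $m$. The characters with $|S(\chi)|\ll Y^{-\eta}$ are negligible, since $m$ is large.

By Proposition \ref{prop:hecke}, the others have the form $\psi\circ N_{A_f/k}$, and we may use $S(\psi)$ to estimate $S(\chi)$. The conductor of $\psi$ divides $\delta\fd$. Indeed $A_f/k$ is unramified outside $\fd$, and at the primes of $\fd$ the character $\psi^\delta$ is trivial on the units congruent to $1$ modulo $\fd$. Apply Lemma \ref{lem:sieve} to $k$, with dyadic values of $\tau$. It shows that the sum of $\sup_t|S(\psi\N^{it})|^{m'-1}$ over these classes is $L^{O(1)}$. So the frequencies above $L^{A_2+2}$ are negligible too. For the remaining $\psi$, apart from the $\N^{it}$, we have $|S(\psi)|\le L^{-A_3}$, because the conductor is not exceptional. Their total relative contribution is $L^{O(A_2)-A_3}=o(1)$.

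The characters $\N^{it}$ give the main term. By \S\ref{s04}\,(a) they produce the $m'$-fold multiplicative convolution of the uniform law on $\varOmega$, evaluated near $t_{\kappa\theta}/\prod_{x\in S}s_x$. The main term does not depend on the class of $u$.

We restate the result. Let $W'(f,S)$ be $c_f/m'!$ times the number of tuples belonging to $u$. Let $U(f,S)$ be the indicator function of the columns for which the part of $Z_f\cdot Z_g$ above $\fd$ is $\sum_{x\in S}x$. Then on each box and each class the mean of $W'(f,S)$ is $1+o(1)$ times that of
\begin{equation}\label{eq:sharp}
c_f\,d_f\;\pi(f,S)\prod_{x\in S}\N x\cdot\frac{U(f,S)}{\E_gU(f,\emptyset)}.
\end{equation}
The number $d_f$ is independent of $S$ and $\fd$. By the class number formula it is $(Q/Y)^m$ divided by the residue of the zeta function of $A_f$, up to a factor bounded above and below and to Euler factors at the primes above $\fm\disc(f)$. Hence $d_f\ge L^{-O(1)}$ by \S\ref{s04}\,(b).

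\medskip\noindent
{\it Step 2. Several rows.} Since $\delta'-3\delta>2\gamma$, restriction maps $\varLambda'$ to the sections on $Z_{f_1}+\dots+Z_{f_n}$ with cokernel of bounded exponent, also when this divisor is closed up over $\varSigma$. The resultants kill the obstruction to separating its components, and the discriminants kill the obstruction to passing to maximal orders. So, for a suitable choice of the fixed factor of $\fd$, the possible tuples of restrictions $(u_1,\dots,u_n)$ form a union of products of classes modulo $\fd$.

The restriction map on $\varLambda'\otimes\R$ has a right inverse of norm $L^{O(A_1)}$, by the separation of the zeros. Its kernel is spanned by lattice vectors of length at most a power of $B$ independent of $m$, which is much smaller than $T$. Hence, on a product of boxes as in Step 1, the number of columns with given possible restrictions is constant up to a factor $1+o(1)$. The exceptions are boxes near the boundary. They carry a proportion $O(L^{-A})$ of the columns through $\bigcup S_i$, since $A_2$ is large.

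We may therefore apply Step 1 to each factor separately, and replace each $W'(f_i,S_i)$ by \eqref{eq:sharp}. The functions $W'(f_i,S_i)$ and $W(f_i,S_i)$ are $O(c_{f_i})$. They differ only if $Z_g$ is tangent to $Z_{f_i}$ at a point of $\varPi_{f_i}$, or passes through one of the $O(1)$ points of $\varPi_{f_i}\smallsetminus S_i$ above $\fd$. By regularity the latter points are not in $\bigcup S_i$. So this concerns a proportion $O(1/Y)$ of the columns through $\bigcup S_i$. The case $n=1$, $S_1=\emptyset$ now gives $c_fd_f=1+o(1)$, and thus the bound for $c_f$. With this bound both exceptional sets are negligible in general.

It remains to average $\prod_iU(f_i,S_i)$. The closed points $x$ of $\bigcup Z_{f_i}$ above $\fd$, but not above $\fm$, lie on $Z_g$ independently, with probability $1/\N x$. Points above $\fm$ never do. A point lying on several $Z_{f_i}$ changes the answer by a factor $1+O(1/\N x)$, and the product of these factors is $1+o(1)$ by admissibility. Transversality at the points of the $S_i$ costs a factor $1+O(1/Y)$. Thus
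\[ \E_g\prod_iU(f_i,S_i)=(1+o(1))\prod_{x\in\bigcup S_i}\N x^{-1}\prod_i\E_gU(f_i,\emptyset), \]
and \eqref{eq:moments} follows.
\end{proof}

\section{The linear system}\label{s4}

We now restrict the reciprocity law \eqref{eq:rec} to the pairs $(f,g)$ with $W(f,g)\ne0$. Every estimate in this section is relative to the norm of the unknowns. This is why no bound for the $\varphi_P$ is needed.

\subsection{Solutions}\label{s41}
A function on a subset of $\varPi$ is \emph{affine} if it has the form $a_0+a_1\log s_x$. Suppose $W(f,g)\ne0$. The sum of an affine function over $Z_f\cap Z_g$ is $ma_0$ plus $a_1$ times \eqref{eq:prod}. So it is a combination of row functions, and also a combination of column functions.

For a column $g$ let $\nu_g$ be the measure $W(\cdot,g)\mu$ on the rows, and put $\varPi_g=\varPi\cap Z_g$. Let $\cV_g\subset L^2(\nu_g)$ be the span of the column functions of $g$ and the functions
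\[ e_x(f)=\one[x\in\varPi_f]\qquad(x\in\varPi_g). \]

An \emph{array} is a function $a(f,x)$ of a row $f$ and a point $x\in\varPi_f$. Its norm is given by $\|a\|^2=\int\E_{x\in\varPi_f}a(f,x)^2\,d\mu(f)$. It is \emph{reduced} if each $a(f,\cdot)$ is orthogonal to the affine functions on $\varPi_f$. Consider triples $u=(a,\ell,\lambda)$, where $a$ is a reduced array, $\ell_f$ is a combination of the row functions of $f$ for each $f$, and $\lambda\in\R$. We measure $\ell$ by the $L^2(\mu)$-norm of its coefficients. Put
\[ X_u(f,g)=\sum_{x\in Z_f\cap Z_g}a(f,x)+\ell_f(g)+\lambda\,r(\kappa,\theta)\qquad(f\in\kappa,\ g\in\theta). \]
We call $u$ a \emph{solution} if $X_u(\cdot,g)\in\cV_g$ for all columns $g$. The following are solutions with $\lambda=0$. Their linear combinations are called \emph{trivial}.
\begin{enumerate}
\item[(i)] $X_u=\sum_{x\in Z_f\cap Z_g}c(x)$ for a function $c$ on $\varPi$. The affine part of $c$ on $\varPi_f$ is moved into $\ell_f$.
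\item[(ii)] $X_u=\sum_z\log|g(z)/T|+\log|f(D')/B^{\delta'}|$ at one infinite place. This is a solution by Weil reciprocity.
\item[(iii)] $X_u=\ell_\kappa(\theta)$, where $\ell_\kappa(\theta)+\ell'_\theta(\kappa)=0$ is a relation as in Proposition \ref{prop:model}\,(2) involving only the functions $1$ and $\fg$.
\end{enumerate}

\begin{prop}\label{prop:rigid}
For large $Y$ every solution is trivial.
\end{prop}

The proof occupies \S\S\ref{s42}--\ref{s45}. In \S\S\ref{s42}--\ref{s44} we fix a column cluster $\theta$.

\subsection{A variance inequality}\label{s42}
Let $Z\subset\varPi$ be a set, depending on $Y$, whose sizes become equidistributed in $\varOmega$. For a row cluster $\kappa$, a function $a$ on $Z$ and $F\in\R$, put
\begin{multline*}
q_\kappa(a,F)=m\,\E_x\rho(x)a(x)^2+m(m-1)\,\E_{x,x'}\rho(x,x')a(x)a(x')\\
+2mF\,\E_x\rho(x)a(x)+F^2 .
\end{multline*}
This is a discrete version of the mean of $(a(s_1)+\dots+a(s_m)+F)^2$.

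\begin{lem}\label{lem:var}
There is a $c>0$ such that, for large $Y$, we have $q_\kappa(a,F)\ge c\,(\E_xa(x)^2+F^2)$ whenever $a$ is orthogonal to the affine functions.
\end{lem}
\begin{proof}
Otherwise there is a sequence of pairs $(a,F)$ of norm one along which $\limsup q_\kappa\le0$. Push the measures with density $a$ forward to $\varOmega$. Along a subsequence they converge weakly to a measure with density $a_\infty\in L^2(\varOmega)$, and $F\to F_\infty$. The last three terms of $q_\kappa$ converge to the corresponding terms for $(a_\infty,F_\infty)$, because $\rho$ is continuous. The first term is lower semicontinuous. Since $\rho$ is positive, it drops in the limit unless $(a_\infty,F_\infty)$ has norm one.

Hence $(a_\infty,F_\infty)$ has norm one, and $\sum_ia_\infty(s_i)+F_\infty=0$ almost surely. Fixing $s_3,\dots,s_m$, we see that $a_\infty(s_1)+a_\infty(s_2)$ is a function of $s_1s_2$ almost everywhere on $\varOmega^2$. So $a_\infty$ is affine. It is also orthogonal to the affine functions. Thus $a_\infty=0$ and $F_\infty=0$, a contradiction.
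\end{proof}

Consider pairs $U=(a,F)$ of an array $a$ and a function $F$ of the row. Integrating $q_\kappa$, with $Z=\varPi_f$, over the rows defines a bounded bilinear form $\langle\ ,\ \rangle_\theta$ on these pairs. Put
\[ [U](f,g)=\sum_{x\in Z_f\cap Z_g}a(f,x)+F(f), \]
and let $\langle\ ,\ \rangle_g$ be the inner product of $L^2(\nu_g)$. By \eqref{eq:moments} with $n=1$,
\begin{equation}\label{eq:first}
\E_g\langle[U],[U']\rangle_g=\langle U,U'\rangle_\theta+o(\|U\|\,\|U'\|).
\end{equation}

Let $\cM$ be the space of pairs with $a$ reduced. By Lemma \ref{lem:var}, the form $\langle\ ,\ \rangle_\theta$ is an inner product on $\cM$, uniformly equivalent to the $L^2$ inner product. We \emph{reduce} an arbitrary pair by removing the affine part $a_0+a_1\log s_x$ from each $a(f,\cdot)$ and adding $ma_0+a_1\log t_{\kappa\theta}$ to $F(f)$. This changes $\langle U,U'\rangle_\theta$ by $o(\|U\|\,\|U'\|)$. Let $\cC_\theta\subset\cM$ be the space of reductions of the pairs $(c,F)$, where $c$ is a function of $x$ alone and $F\in\cA_\theta$.

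\subsection{Good columns}\label{s43}
For a column $g$, a row cluster $\kappa$, and $S\subset\varPi_g$ with $|S|\le2$, put
\[ M_\kappa(S)=\int_{f\in\kappa,\ S\subset\varPi_f}\frac{W(f,g)}{\pi(f,S)}\,d\mu(f). \]
For $x\in\varPi_g$ put
\[ \varTheta(x)=\sum_\kappa\Big((M_\kappa(x)-1)^2+Q^{-1}\sum_{x'\in\varPi_g\smallsetminus x}(M_\kappa(x,x')-1)^2\Big). \]

\begin{lem}\label{lem:conc}
Fix a row $f_0$ and $S_0\subset\varPi_{f_0}$ with $|S_0|\le2$. Give the columns the probability law with density proportional to $W(f_0,S_0)$. Then, uniformly in $f_0$ and $S_0$, the following quantities tend to zero in mean:
\[ (M_\kappa(\emptyset)-1)^2,\qquad Q^{-1}\sum_{x\in\varPi_g}\varTheta(x),\qquad\varTheta(x)\quad(x\in S_0). \]
Moreover $|\varPi_g|/Q\to1$ in mean square, and the sizes in $\varPi_g$ become equidistributed in probability.
\end{lem}
\begin{proof}
The law has density at most $L^{O(1)}$ with respect to the uniform law on the columns through $S_0$. Under the latter, the events $x\in Z_g$ for $x\notin S_0$ have probability $1/\N x$ and are pairwise independent, up to a negligible error. Also $\sum_{x\in\varPi}1/\N x=(1+o(1))Q$, and similarly for sizes in an interval. So the normalized counts have variance $O(1/Q)$. This proves the last sentence.

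For the other assertions expand the squares. The constant terms have just been treated. Each remaining term is a sum, over one or two further rows, of moments as in Proposition \ref{prop:moments}. Suppose first that we use \eqref{eq:moments} for all data. A further row has to pass through the points prescribed for it, which costs the factor \eqref{eq:inc}. This cancels against the powers of $\N x$ in \eqref{eq:moments}, leaving one factor $1/\N x$ for each point $x\notin S_0$. Such a point is summed over $\varPi$ with weight $Q^{-1}$. So the linear and the quadratic terms each have mean $1+o(1)$, as required.

For irregular data we have \eqref{eq:crude}, which loses a factor $L^{O(1)}$. Data are irregular in three cases. A pair of rows may be irregular; this has proportion $O(L^{-A})$ by \eqref{eq:reg}. A further row may pass through a point prescribed only for another row; this has proportion $O(1/Y)$. Finally a summed point may lie on $Z_{f_0}$; these points, including those of $S_0$, contribute $L^{O(1)}/Y$. All three cases are negligible, since $A$ is large.
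\end{proof}

Let $\varepsilon$ tend to zero sufficiently slowly as $Y\to\infty$. Call $g$ \emph{good} if the numbers $|M_\kappa(\emptyset)-1|$, $Q^{-1}\sum_x\varTheta(x)$, $\big||\varPi_g|/Q-1\big|$ and the discrepancy of the sizes in $\varPi_g$ are at most $\varepsilon^2$. Call $x\in\varPi_g$ \emph{typical} if $\varTheta(x)\le\varepsilon$. A good column has at most $\varepsilon Q$ points which are not typical. Let $\nu_g'$ be zero if $g$ is not good, and otherwise the restriction of $\nu_g$ to the rows which meet $Z_g$ in typical points only.

Apply Lemma \ref{lem:conc} with $S_0=\{x,x'\}$, and sum over $x'$. For each $f$ and $x\in\varPi_f$, the columns for which $f$ is lost in passing from $\nu_g$ to $\nu'_g$ carry a proportion $o(1)$ of the mass of $W(f,\{x\})$. By Cauchy's inequality we get, for every pair $U$,
\begin{equation}\label{eq:lost}
\E_g\int[U]^2\,d(\nu_g-\nu_g')=o(\|U\|^2).
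\end{equation}

\begin{lem}\label{lem:gram}
Let $g$ be good. In $L^2(\nu_g')$, every element $V$ of $\cV_g$ can be written as $\sum_{x\ \mathrm{typical}}\beta(x)e_x+\ell'$, where $\ell'$ is a combination of column functions with coefficient vector of length $|\ell'|$, and
\[ Q^{-1}\sum_x\beta(x)^2+|\ell'|^2\ll\int V^2\,d\nu_g' . \]
\end{lem}
\begin{proof}
By \S\ref{s41} the affine part of $\beta$ can be moved into $\ell'$ without changing $V$. So we may assume that $\beta$ is orthogonal to the affine functions on the set $Z$ of typical points. The sizes in $Z$ are equidistributed.

We compute on one cluster $\kappa$. With respect to $\nu_g$, the function $e_x$ has mass $m\rho(x)M_\kappa(x)/Q$, and $e_xe_{x'}$ has mass $m(m-1)\rho(x,x')M_\kappa(x,x')/Q^2$. For typical $x$, the rows through $x$ and some non-typical point have mass
\[ \ll Q^{-2}\sum_{x'\ \mathrm{not\ typical}}M_\kappa(x,x')\ll\varepsilon/Q, \]
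by Cauchy's inequality and $\varTheta(x)\le\varepsilon$. In the same way, all rows through a non-typical point have total mass $O(\varepsilon)$.

So we may replace $\nu'_g$ by $\nu_g$, then every $M_\kappa$ by $1$, and finally the column functions of $g$ by those of $\theta$. For the off-diagonal terms we use the Hilbert--Schmidt norm. The result is
\[ \int V^2\,d\nu'_g=\sum_\kappa q_\kappa\big(\beta,\ell'(\kappa)\big)+o\Big(Q^{-1}\sum_x\beta(x)^2+|\ell'|^2\Big). \]
Now apply Lemma \ref{lem:var} and Proposition \ref{prop:model}\,(1).
\end{proof}

\subsection{Orthogonality}\label{s44}
Let $\pr_g$ be the orthogonal projection of $L^2(\nu_g')$ onto the image of $\cV_g$.

\begin{lem}\label{lem:orth}
If $U\in\cM$ is orthogonal to $\cC_\theta$ with respect to $\langle\ ,\ \rangle_\theta$, then
\[ \E_g\int(\pr_g[U])^2\,d\nu_g'=o(\|U\|^2). \]
\end{lem}
\begin{proof}
By Lemma \ref{lem:gram}, the integral is bounded by a constant times
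\[ Q\sum_{x\ \mathrm{typical}}\Big(\int[U]e_x\,d\nu'_g\Big)^2+\sum_{\ell'}\Big(\int[U]\ell'\,d\nu'_g\Big)^2, \]
where $\ell'$ runs through the column functions. A typical $e_x$ has mass $O(1/Q)$, and each row meets $Z_g$ in $m$ points. So by Cauchy's inequality and \eqref{eq:lost} we may replace $\nu_g'$ by $\nu_g$. We then extend the average to all columns and the sum to all $x\in\varPi_g$.

Write $U=(a,F)$. For $x\in\varPi$, the quantity $\one[x\in Z_g]\langle[U],e_x\rangle_g$ equals
\[ \int_{x\in\varPi_f}\Big((a(f,x)+F(f))\,W(f,\{x\})+\sum_{x'\ne x}a(f,x')\,W(f,\{x,x'\})\Big)d\mu(f). \]
Square this and average over $g$. If we use \eqref{eq:moments} with $n=2$ for all data, we obtain
\[ \N x\,\langle U,(\one_x,0)\rangle_\theta^2+o\big(\N x\,\langle|U|,(\one_x,0)\rangle_\theta^2\big), \]
where $|U|=(|a|,|F|)$. By \eqref{eq:inc}, the arrays $\one_x$ have disjoint supports and square norm comparable to $1/(Q\,\N x)$. Multiply by $Q$ and sum over $x$. The second term gives $o(\|U\|^2)$ by Bessel's inequality. So does the first, because $U$ is orthogonal to the reduction of every pair $(c,0)$, and reduction changes the form by $o(1)$.

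It remains to consider irregular data. For fixed $x$ and fixed $(f,x')$, the second row and its second point give irregular data in a proportion $O(L^{-A}+Y^{-1})$ of the cases. By \eqref{eq:crude} we lose a factor $L^{O(1)}$. If the two second points coincide we lose a further factor $O(Y)$, but this has proportion $O(1/(QY))$. By the inequality $2|uu'|\le u^2+u'^2$, the irregular data contribute $o(\|U\|^2)$.

In the terms with $\ell'$ we may use the column functions of $\theta$, at the cost of $O(1/L)$. The same computation then applies, with $(0,\ell')$ in place of $(\one_x,0)$.
\end{proof}

\subsection{End of the proof}\label{s45}
We need one more remark. Give $\varPi$ the weights $1/(Q\,\N x)$, and let $c$ be a function on $\varPi$ which is orthogonal to the affine functions. Let $\phi$ be $1$ or $\log s_x$. Expanding the square and using \eqref{eq:inc}, we find
\[ \int\Big(Q^{-1}\sum_{x\in\varPi_f}c(x)\phi(x)\Big)^2d\mu(f)=o(\|c\|^2). \]
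Thus:
\begin{equation}\label{eq:almost}
\text{For such $c$, the reduction of $(c,0)$ differs from $(c,0)$ by $o(\|c\|)$.}
\end{equation}
On the other hand, if $c$ is affine, then the reduction of $(c,0)$ has the form $(0,F)$ with $F\in\cA_\theta$. So in the definition of $\cC_\theta$ we may assume $c$ to be orthogonal to the affine functions.

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
It suffices to show that every solution $u=(a,\ell,\lambda)$ of norm one has distance $o(1)$ from the space of trivial solutions. For then no non-zero solution is orthogonal to that space.

Let $\ell^\theta(f)$ be obtained from $\ell_f$ by replacing the row functions of $f$ with those of its cluster and evaluating at $\theta$. Put
\[ u^\theta=\big(a,\ \ell^\theta+\lambda r(\cdot,\theta)\big)\in\cM . \]
On the columns in $\theta$, the functions $X_u$ and $[u^\theta]$ differ by $O(1/L)$ in mean square. Let $U\in\cM$ have norm one and be orthogonal to $\cC_\theta$. By \eqref{eq:first} and \eqref{eq:lost}, and since $X_u(\cdot,g)\in\cV_g$, we have
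\[ \langle u^\theta,U\rangle_\theta=\E_g\int X_u\,[U]\,d\nu_g'+o(1)=\E_g\int X_u\,\pr_g[U]\,d\nu_g'+o(1). \]
This is $o(1)$ by Lemma \ref{lem:orth}. Hence, for every solution of bounded norm:
\begin{equation}\label{eq:near}
\text{For every $\theta$, the distance from $u^\theta$ to $\cC_\theta$ is $o(1)$.}
\end{equation}

Use \eqref{eq:near} for one $\theta$, together with \eqref{eq:almost}. We get $a=c+o(1)$, where $c$ is a function on $\varPi$ of bounded norm, orthogonal to the affine functions. Subtract the corresponding trivial solution of type (i). We obtain a solution of bounded norm with $a=o(1)$.

Apply \eqref{eq:near} to this new solution. By \eqref{eq:almost}, the function of $x$ occurring in the nearest element of $\cC_\theta$ has norm $o(1)$. So for every $\theta$ the distance in $L^2(\mu)$ from $\ell^\theta+\lambda r(\cdot,\theta)$ to $\cA_\theta$ is $o(1)$.

Decompose the coefficients of $\ell$ into a part which is constant on each cluster and a part with mean zero on each cluster. The elements of $\cA_\theta$ and $r(\cdot,\theta)$ are constant on clusters. So the second part is $o(1)$, by the linear independence of the row functions in Proposition \ref{prop:model}\,(1). The first part, together with $\lambda$, satisfies up to $o(1)$ a fixed finite system of linear equations, namely that of Proposition \ref{prop:model}\,(2). It therefore lies within $o(1)$ of an exact solution of this system. By that proposition and \eqref{eq:weil}, an exact solution has $\lambda=0$, and it is the sum of a combination of the relations \eqref{eq:weil} and a relation of type (iii). By \eqref{eq:norm}, the former lies within $o(1)$ of a combination of trivial solutions of type (ii).
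\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f$ be a row and $g$ a column with $W(f,g)\ne0$. Write $\varphi_f$ and $\varphi_g$ for the homomorphisms on $A_f^\times$ and $A_g^\times$ given by the $\varphi_P$. In \eqref{eq:rec}, the points of $D$ contribute a function of $g$ alone, and those of $D'$ a function of $f$ alone. By bilinearity, the congruences at $\varSigma$ and \eqref{eq:trop}, the number $R\{f,g\}$ differs from $r(\kappa,\theta)$ by functions of the same two kinds. Thus
\begin{equation}\label{eq:final}
\varphi_f(g)+\alpha(f)-r(\kappa,\theta)=\varphi_g(f)+\beta(g)
\end{equation}
for suitable functions $\alpha$ and $\beta$.

By Dirichlet's unit theorem, a real homomorphism on a finitely generated subgroup of the multiplicative group of a number field is a linear combination of logarithms of absolute values. We apply this to $\varphi_f$ and $\varphi_g$, on the groups generated by the restrictions of the columns and of the rows. The places above $\varSigma$ and $\infty$ give row functions and column functions, respectively, by \eqref{eq:low}.

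Outside $\varSigma$, the divisors $Z_f$ and $Z_g$ meet transversally, in points of $\varPi_f$. So the remaining places of $A_f$ contribute $\sum_{x\in Z_f\cap Z_g}a(f,x)$ for some array $a$, and a function of $f$ which comes from the poles of $g$. In the same way, the remaining places of $A_g$ contribute a combination of the $e_x$ and a function of $g$. Move the affine part of $a$ into the row functions. Then the left hand side of \eqref{eq:final} is $X_u(f,g)$ for a triple $u$ with $\lambda=-1$, and the right hand side lies in $\cV_g$. So $u$ is a solution which is not trivial. For large $Y$ this contradicts Proposition \ref{prop:rigid}. Hence $\partial$ is surjective.
\end{proof}

\end{document}
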